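\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\phi}{\varphi}
\renewcommand{\a}{\mathbf{a}}
\renewcommand{\b}{\mathbf{b}}
\renewcommand{\c}{\mathbf{c}}
\renewcommand{\d}{\mathbf{d}}
\renewcommand{\u}{\mathbf{u}}
\renewcommand{\v}{\mathbf{v}}
\newcommand{\w}{\mathbf{w}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\var}{var}

\theoremstyle{plain}
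\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title{Fourier transform and ergodic measures for non-linear interval maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\widehat{\mu}(\xi) \to 0$ as $|\xi| \to \infty$ for every ergodic measure $\mu$ of positive dimension and finite Lyapunov exponent for a non-linear $C^2$ expanding map. No Gibbs or mixing property is assumed. The same holds for every ergodic measure of positive entropy for an arbitrary real analytic interval map. For equilibrium states we find the sharp dependence of the decay rate on the variations of the potential.
\end{abstract}

\maketitle

\section{Introduction}

The Fourier transform of a Borel probability measure $\mu$ on $\R$ is the function
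$$\widehat{\mu}(\xi) = \int e^{-2\pi i \xi x} \, d\mu(x), \quad \xi \in \R,$$
and $\mu$ is a \textit{Rajchman measure} if $\widehat\mu(\xi) \to 0$ as $|\xi| \to \infty$, see \cite{Lyons}. When $\mu$ is invariant under an interval map $T$, this property depends on the shape of $T$. For $T(x) = 3x \bmod 1$ we have $\widehat\mu(3n) = \widehat\mu(n)$ for all $n \in \Z$, so Lebesgue measure is the only invariant Rajchman measure. Non-linear maps behave very differently. Following Kaufman \cite{Kaufman} and Queff\'elec and Ramar\'e \cite{QR}, Jordan and Sahlsten \cite{JS} investigated which invariant measures of the \textit{Gauss map} $x \mapsto 1/x \bmod 1$ are Rajchman. They proved polynomial decay for Gibbs measures of dimension greater than $1/2$ under a tail condition. Bourgain and Dyatlov \cite{BD} treated Patterson--Sullivan measures using sum-product estimates. Sahlsten and Stevens \cite[Theorem 1.1]{SS} then obtained polynomial decay for the non-atomic equilibrium states of potentials with exponentially vanishing variations, for any totally non-linear expanding map with finitely many full branches which is either $C^2$ on all of $[0,1]$, or analytic on disjoint intervals.

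The assumptions on the map have since been relaxed considerably. For Bernoulli measures, Algom, Rodriguez Hertz and Wang proved the Rajchman property under an aperiodicity condition \cite{ARW1}. They \cite{ARW2} and Baker and Sahlsten \cite{BS} proved polynomial decay for non-linear $C^2$ systems with overlaps. Together with the work of Baker and Banaji \cite{BB1} and of Algom, Chang, Wu and Wu \cite{ACWW}, this covers the Bernoulli measures of all analytic systems containing a non-affine map. For Gibbs measures, Baker, Khalil and Sahlsten \cite{BKS} reached higher dimensions, and Leclerc, Paukkonen and Sahlsten \cite{LPS} reached overlaps, countable alphabets and some $C^{1+\alpha}$ systems. Explicit exponents for Patterson--Sullivan measures are given in \cite{LS}, and examples of slow decay or no decay in \cite{BB2,ABRS}.

All of these results concern Bernoulli or Gibbs measures, and their proofs rely on the near independence of the digits. The purpose of this paper is to remove this assumption on the measure. We show that non-linearity and positive entropy already force Fourier decay, and that the Gibbs property only governs its rate.

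Let us fix the setting. Let $\cA$ be a finite or countable alphabet, and let $f_a : [0,1] \to [0,1]$, $a \in \cA$, be $C^2$ maps with non-vanishing derivative. For $\a = a_1 \dots a_n \in \cA^n$ write $f_\a = f_{a_1} \circ \dots \circ f_{a_n}$ and $I_\a = f_\a([0,1])$. Throughout we assume:
\begin{itemize}
\item[(1)] \textit{Uniform contraction}: there are $D \geq 1$ and $\gamma > 1$ such that $\|f_\a'\|_\infty \leq D\gamma^{-n}$ for all $n \in \N$ and $\a \in \cA^n$.
\item[(2)] \textit{Bounded distortions}: $\sup_{a \in \cA} \|f_a''/f_a'\|_\infty < \infty$.
\end{itemize}
Define $\pi : \cA^\N \to [0,1]$ by $\pi\omega = \lim_{n} f_{\omega_1 \dots \omega_n}(0)$ and put $K = \pi(\cA^\N)$. Let $\P$ be an ergodic probability measure for the shift $\sigma$ on $\cA^\N$, and let $\mu = \pi\P$. We write $p_\a = \P([\a])$ for the mass of a cylinder. The next condition is automatic when $\cA$ is finite.
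\begin{itemize}
\item[(3)] \textit{Finite entropy and Lyapunov exponent}: $\sum_{a \in \cA} p_a \big(|\log p_a| + \big|\log |I_a|\big|\big) < \infty$.
\end{itemize}
We denote the entropy by $h$ and the Lyapunov exponent by $\lambda = -\int \log |f_{\omega_1}'(\pi\sigma\omega)| \, d\P$, and we put $\Hd \mu = \inf\{\Hd E : \mu(E) > 0\}$. The intervals $I_a$ may overlap. If their interiors are disjoint, then the $f_a$ are the inverse branches of an expanding Markov map $T$, every non-atomic ergodic measure of $T$ on $K$ has the form $\pi\P$, and $\Hd \mu = h/\lambda$ under (3) \cite[Section 4.4]{MU}. In that case positive dimension means positive entropy.

In \cite{SS} the map $T$ is called \textit{totally non-linear} if $\tau = \log |T'|$ is not of the form $\psi_0 + g \circ T - g$ with $g \in C^1$ and $\psi_0$ constant on each $I_a$. Differentiating this relation and putting $u = -g' \circ \pi$ leads to the cohomological equation
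\begin{equation}\label{eq:cohom}
u(\sigma\omega) = \frac{f_{\omega_1}''(\pi\sigma\omega)}{f_{\omega_1}'(\pi\sigma\omega)} + f_{\omega_1}'(\pi\sigma\omega) \, u(\omega).
\end{equation}
A general ergodic measure may only see a part of $T$, so we formulate non-linearity relative to the measure.
\begin{itemize}
\item[(4)] \textit{Non-linearity on $\mu$}: no measurable function $u : \cA^\N \to \R$ satisfies \eqref{eq:cohom} $\P$ almost everywhere and vanishes on a set of positive measure.
\end{itemize}
This holds if \eqref{eq:cohom} has no measurable solution, which is the measurable form of total non-linearity. By Lemma \ref{lma:N} it also holds if
\begin{equation}\label{eq:second}
f_{\omega_1 \dots \omega_n}''(\pi\sigma^n\omega) \neq 0 \quad \text{for all } n \geq 1 \text{ and } \P \text{ almost every } \omega.
\end{equation}
For a Markov map, \eqref{eq:second} says that $(T^n)'' \neq 0$ almost everywhere for every $n \geq 1$.

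\begin{thm}\label{thm:main}
Suppose that \emph{(1)--(4)} hold and that $\Hd \mu > 0$. Then $\widehat\mu(\xi) \to 0$ as $|\xi| \to \infty$.
\end{thm}

Since overlaps, countable alphabets and arbitrary ergodic measures are allowed, Theorem \ref{thm:main} survives inducing. Thus we can also dispense with expansion and the Markov property, and admit critical and neutral points.

\begin{thm}\label{thm:maps}
Let $\mu$ be an ergodic invariant measure of positive entropy for a map $T$. Then $\mu$ is a Rajchman measure in each of the following cases.
\begin{itemize}
\item[(1)] $T$ is a $C^2$ map of a compact interval or of the circle, and $(T^n)'' \neq 0$ holds $\mu$ almost everywhere for every $n \geq 1$.
\item[(2)] $T$ is any real analytic map of a compact interval, or any real analytic map of the circle $\R/\Z$ which is not of the form $x \mapsto dx + c$.
\item[(3)] $T$ is the Gauss map and $\mu$ has finite Lyapunov exponent.
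\end{itemize}
Moreover, if $T(x) = dx \bmod 1$ for an integer $d \geq 2$, then $F\mu$ is a Rajchman measure for every $C^2$ diffeomorphism $F$ of $[0,1]$ with $F'' \neq 0$ $\mu$ almost everywhere.
\end{thm}

On the circle the Rajchman property refers to integer frequencies. The same method gives rates for equilibrium states. Let $\cA$ be finite. A continuous potential $\phi : \cA^\N \to \R$ is \textit{normalised} if $\sum_a e^{\phi(a\omega)} = 1$ for all $\omega$. Its equilibrium states are the probability measures with $\cL_\phi^* \P = \P$, where $\cL_\phi F(\omega) = \sum_a e^{\phi(a\omega)} F(a\omega)$. There is only one if the variations
$$\var_n(\phi) = \sup\{|\phi(\omega) - \phi(\omega')| : \omega_1 \dots \omega_n = \omega_1' \dots \omega_n'\}$$
are summable \cite{Walters}.

\begin{thm}\label{thm:rate}
Let $\cA$ be finite and suppose that $K$ is not a single point. Assume that either
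\begin{itemize}
\item[(1)] there is no continuous $u : K \to \R$ such that $u \circ \pi$ solves \eqref{eq:cohom} on $\cA^\N$, or
\item[(2)] the maps $f_a$ are real analytic and at least one of them is not affine.
\end{itemize}
Let $\P$ be the equilibrium state of a normalised potential $\phi$ with summable variations. Then there are $\alpha, c, C > 0$ such that for all large $|\xi|$ we have
$$|\widehat\mu(\xi)| \leq C \big( |\xi|^{-\alpha} + \var_{\lfloor c \log |\xi| \rfloor}(\phi) \big).$$
\end{thm}

Theorem \ref{thm:rate} contains \cite[Theorem 1.1]{SS}. Indeed, a potential with exponentially vanishing variations has the same equilibrium state as a normalised one with this property \cite{PP}, and for such a potential the bound is polynomial. If $K = [0,1]$, a continuous solution of \eqref{eq:cohom} integrates to a $C^1$ cohomology, so total non-linearity implies (1). In the analytic case it implies (2).

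Our last theorem shows that the hypotheses on entropy and Lyapunov exponent are needed, and that the rates cannot be improved.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(1)] The Gauss map has a non-atomic ergodic measure of finite Lyapunov exponent which is not Rajchman. It also has an ergodic measure of finite positive entropy which is not Rajchman.
\item[(2)] Let $f_0(x) = x/3$ and $f_1(x) = (4 + x + x^2)/6$. Let $v_n \downarrow 0$ be such that $2^{n/2} v_n$ is eventually increasing. Then there is a normalised potential $\phi$ with $\var_n(\phi) = O(v_n)$, and an ergodic equilibrium state of $\phi$ satisfying the assumptions of Theorem \ref{thm:main}, such that
$$\limsup_{\xi \to \infty} \frac{|\widehat\mu(\xi)|}{v_{\lceil \log_2 \xi \rceil + 1}} > 0.$$
\end{itemize}
\end{thm}

Thus the decay in Theorem \ref{thm:main} can be arbitrarily slow, and the second term in Theorem \ref{thm:rate} is sharp up to the constants. For instance, when $\var_n(\phi) = O(n^{-s})$ with $s > 1$, the optimal general bound is $O((\log |\xi|)^{-s})$. Let us compare these results further with earlier work.

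\begin{remark}
\begin{itemize}
\item[(1)] Total non-linearity of $T$ alone cannot replace condition (4). If $T$ has the inverse branches $x/5$ and $(x+2)/5$ and a third non-affine branch, then the first two generate a $\times 5$ invariant measure of positive entropy which is not Rajchman. The $C^\infty$ example of \cite{ABRS} also violates (4), with $u = 0$.
\item[(2)] Baker and Banaji \cite{BB2} consider finite $C^2$ systems in which each $f_\a''$ has finitely many zeros. They prove that the Bernoulli measures are Rajchman, except in the case where the system is conjugate to a linear but not to a self-similar one, which they leave open. Theorem \ref{thm:main} covers that case, by \eqref{eq:second} and Lemma \ref{lma:tree}(1). The last statement of Theorem \ref{thm:maps} was known for Bernoulli measures \cite{Kaufman2,MS,BB1,ACWW,BB2}.
\item[(3)] For H\"older potentials, case (1) of Theorem \ref{thm:rate} is essentially contained in \cite{LPS}. Case (2) includes the Gibbs measures of analytic expanding circle maps that are smoothly conjugate, but not equal, to a linear map. Leclerc and Ren \cite{LR} point to these as a gap in the literature. The statement of \cite[Theorem 1.1]{LPS} asks only for summable variations. Theorem \ref{thm:sharp}(2) with $v_n = n^{-2}$ shows that a polynomial rate needs more, so we understand that result as one about H\"older potentials.
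\item[(4)] We do not determine the optimal $\alpha$, nor which measures of zero entropy are Rajchman. Theorem \ref{thm:rate} does not recover the polynomial rates of \cite{JS,LPS} for infinite alphabets.
\end{itemize}
\end{remark}

The following problem seems a natural next step.

\begin{question}
Let $\mu$ be an ergodic measure of positive entropy for a complex polynomial of degree at least two, and suppose that $\mu$ gives zero mass to lines. Is $\mu$ a Rajchman measure on $\R^2$?
\end{question}

\textbf{Strategy and organisation of the proof.} We follow the scheme of averaging, flattening and non-concentration, which goes back to Kaufman \cite{Kaufman2} and was made systematic in \cite{BKS}. Each step has to be carried out without independence. In Section \ref{sec:regular} we condition on the past, as in \cite{HS}, to show that $\mu$ branches at most scales. In Section \ref{sec:reduction} we bound $\widehat\mu(\xi)$ by Fourier transforms of small pieces of $\mu$, evaluated at frequencies given by the derivatives $f_\a'$. In Section \ref{sec:flat} we show that these transforms are small outside a sparse set of frequencies.

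The main new step, in Section \ref{sec:nonconc}, shows that the derivatives avoid this set. No spectral gap is available. Instead we observe that if $f_{\a\c}'(x)$ and $f_\c'(x)$ both lie in sparse sets, then so does their quotient $f_\a'(f_\c(x))$. By non-linearity this confines $f_\c(x)$ to a sparse set, which is unlikely when $\Hd \mu > 0$. So the events of concentration at different word lengths are almost disjoint, and one of them must have small probability. Section \ref{sec:proofs} completes the proofs of Theorems \ref{thm:main}--\ref{thm:rate}, and Section \ref{sec:examples} contains the examples.

\section{Regular part of the measure and stopping words}\label{sec:regular}

\subsection{Symbolic and thermodynamic preliminaries}

We write $e(t) = e^{-2\pi i t}$. The notation $A \lesssim B$ means $A \leq CB$, where $C$ depends only on the system, the measure and parameters already fixed, and $A \asymp B$ means $A \lesssim B \lesssim A$. Balls are closed. As $|\widehat\mu|$ is even, we only consider $\xi > 0$.

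For a word $\a$ put $N_\a = f_\a''/f_\a' = (\log |f_\a'|)'$. The chain rule gives
\begin{equation}\label{eq:chain}
N_{\a\b} = N_\b + f_\b' \cdot (N_\a \circ f_\b).
\end{equation}
By (1) and (2), the supremum $B$ of $\|N_\a\|_\infty$ over all words is finite. Hence
\begin{equation}\label{eq:distortion}
|f_\a'(x)| \asymp |I_\a|, \qquad |I_{\a\b}| \asymp |I_\a| |I_\b|, \qquad \|f_\a''\|_\infty \leq BD.
\end{equation}
A \textit{past} is a left-infinite word $\zeta = \dots \zeta_{-1} \zeta_0$. By \eqref{eq:chain}, the functions $N_{\zeta_{-n+1} \dots \zeta_0}$ converge uniformly to a continuous function $N_\zeta$, with error at most $BD\gamma^{-n}$. Identity \eqref{eq:chain} remains true with $\zeta$ in place of $\a$.

We extend $\P$ to an ergodic measure on $\cA^\Z$, still denoted by $\P$. For $\omega \in \cA^\Z$ let $\omega^- = \dots \omega_{-1}\omega_0$ and $\omega^+ = \omega_1 \omega_2 \dots$. Functions on $\cA^\N$, such as $\pi$, are regarded as functions of $\omega^+$. Define
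$$N(\omega) = N_{\omega^-}(\pi\omega), \qquad g_\a(\omega^+) = \P(\omega_{-n+1} \dots \omega_0 = \a \mid \omega^+), \quad \a \in \cA^n.$$
By invariance, for every $L \in \N$ we have
\begin{equation}\label{eq:invariance}
\widehat\mu(\xi) = \int \sum_{\a \in \cA^L} g_\a(\omega) \, e(\xi f_\a(\pi\omega)) \, d\P(\omega).
\end{equation}

In the setting of Theorem \ref{thm:rate} we have $g_\a(\omega) = e^{S_n\phi(\a\omega)}$, where $S_n \phi = \sum_{j < n} \phi \circ \sigma^j$. Since the variations are summable and $p_{\a\b} = \int_{[\b]} g_\a \, d\P$, this gives
\begin{equation}\label{eq:gibbs}
g_\a(\omega) \asymp p_\a \quad \text{and} \quad p_{\a\b} \asymp p_\a p_\b.
\end{equation}
When $\cA$ is finite we put $\gamma_0 = \min_{a,x} |f_a'(x)| \in (0,1)$.

\subsection{Regular words}

In place of large deviations we only use the following limits.

\begin{lemma}\label{lma:regular}
Assume \emph{(1)--(3)} and put $\delta = \Hd \mu$. For $\P$ almost every $\omega$, writing $\c = \omega_1 \dots \omega_n$, the three quantities
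$$-\tfrac{1}{n} \log p_\c, \qquad -\tfrac{1}{n} \log \P([\c] \mid \omega^-), \qquad -\tfrac{1}{n} \log g_\c(\sigma^n\omega)$$
converge to $h$, and $-\frac{1}{n} \log |I_\c| \to \lambda \geq \log \gamma$. Moreover,
$$\liminf_{s \to 0} \frac{\log \mu(B(\pi\omega,s))}{\log s} \geq \delta.$$
\end{lemma}

\begin{proof}
The first limit is the Shannon--McMillan--Breiman theorem. The second and third quantities are Birkhoff averages of $-\log \P([\omega_1] \mid \omega^-)$ and $-\log g_{\omega_1}(\sigma\omega)$, both of which have integral $h$. The fourth limit follows from Birkhoff's theorem and \eqref{eq:distortion}. Finally, $\Hd \mu$ is the essential infimum of the lower local dimension.
\end{proof}

\subsection{Stopping words and branching}

For $0 < r < 1$ let $\cW_r$ be the set of words $\b = b_1 \dots b_m$ with $|I_\b| \leq r < |I_{b_1 \dots b_{m-1}}|$, where the empty word corresponds to $[0,1]$. Every $\omega \in \cA^\N$ has exactly one prefix in $\cW_r$. Let $\cG_r$ be the $\sigma$-algebra generated by the cylinders $[\b]$, $\b \in \cW_r$. As $r \downarrow 0$, these $\sigma$-algebras increase to the Borel $\sigma$-algebra of $\cA^\N$. We measure the failure of $\mu$ to branch by
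$$\beta(v) = \sup_{0 < r < 1} \P\big( \Var(\pi \mid \cG_r) < v r^2 \big), \quad v > 0.$$

\begin{lemma}[Branching]\label{lma:branching}
Under the assumptions of Theorem \ref{thm:main}, $\beta(v) \to 0$ as $v \to 0$. Under the assumptions of Theorem \ref{thm:rate}, $\beta(v) = 0$ for some $v > 0$.
\end{lemma}

\begin{proof}
We use the formula $\Var X = \frac12 \E|X - X'|^2$, where $X'$ is an independent copy of $X$. Together with \eqref{eq:distortion} it gives $\Var f_\b(X) \gtrsim |I_\b|^2 \Var X$.

In the setting of Theorem \ref{thm:rate}, the law of $\sigma^{|\b|}\omega$ given $[\b]$ is $p_\b^{-1} g_\b \, d\P \gtrsim d\P$. Also $|I_\b| \gtrsim r$ for $\b \in \cW_r$, as $\cA$ is finite. Hence $\Var(\pi \mid \cG_r) \gtrsim r^2 \Var \pi$. Here $\Var \pi > 0$ because $\mu$ has support $K$. We turn to the first claim.

\textbf{Step 1.} We show that $\Var(\pi \mid \omega^-) > 0$ almost surely. Let $z = \E(\pi \mid \omega^-)$. It is enough to prove that $\P(\pi = z) = 0$. Put $s_n = D\gamma^{-n}$ and $\eps = \frac{\delta}{4} \log \gamma$. By Lemma \ref{lma:regular}, with probability tending to $1$ the word $\c = \omega_1 \dots \omega_n$ satisfies
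$$\P([\c] \mid \omega^-) \leq e^{\eps n} p_\c \quad \text{and} \quad \mu(B(\pi\omega,s_n)) \leq s_n^{\delta/2}.$$
Fix $\omega^-$. If $\pi\omega = z$, then $z \in I_\c$, and so $I_\c \subset B(z,s_n)$. The conditional probability that $\pi\omega = z$ and both inequalities hold is therefore zero if $\mu(B(z,s_n)) > s_n^{\delta/2}$, and otherwise it is at most
$$e^{\eps n} \sum_{\c \in \cA^n : \, z \in I_\c} p_\c \leq e^{\eps n} \mu(B(z,s_n)) \leq e^{\eps n} s_n^{\delta/2}.$$
This tends to $0$, which proves the claim.

\textbf{Step 2.} Let $t = t(\omega)$ be the length of the prefix of $\omega^+$ in $\cW_r$. We show that for every measurable $G \subset \cA^\Z$, uniformly in $r$,
\begin{equation}\label{eq:domination}
\P(\sigma^{t}\omega \in G) \lesssim \int_G \big(1 + \big|\log |I_{\omega_0}|\big|\big) \, d\P.
\end{equation}
By invariance, the left-hand side equals $\int_G \sharp\{m \geq 1 : \omega_{-m+1} \dots \omega_0 \in \cW_r\} \, d\P$. Put $\ell_m = |I_{\omega_{-m+1} \dots \omega_{-1}}|$. Every $m$ counted here satisfies $r < \ell_m \lesssim r/|I_{\omega_0}|$ by \eqref{eq:distortion}. Since $\ell_{m+k} \leq D\gamma^{-k} \ell_m$, the number of such $m$ is $O(1 + |\log |I_{\omega_0}||)$.

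\textbf{Step 3.} Put $V(\omega) = |I_{\omega_0}|^2 \Var(\pi \mid \omega^-) > 0$, and let $\cF$ be generated by $\omega^-$ and $\cG_r$. If $\b$ is the prefix of $\omega^+$ in $\cW_r$, then $\pi\omega = f_\b(\pi\sigma^t\omega)$ and $|I_\b| \gtrsim r |I_{\omega_t}|$. As $t$ is a stopping time, there is a constant $c > 0$ with $\Var(\pi \mid \cF) \geq c r^2 V \circ \sigma^t$. Hence for every $v > 0$,
$$\Var(\pi \mid \cG_r) \geq \E\big(\Var(\pi \mid \cF) \mid \cG_r\big) \geq c v r^2 \, \P(V \circ \sigma^t \geq v \mid \cG_r).$$
By Markov's inequality and \eqref{eq:domination},
$$\beta(cv/2) \leq 2 \sup_r \P(V \circ \sigma^t < v) \lesssim \int_{\{V < v\}} \big(1 + \big|\log |I_{\omega_0}|\big|\big) \, d\P.$$
The right-hand side tends to $0$ as $v \to 0$, by (3) and Step 1.
\end{proof}

\section{Reduction to exponential sums}\label{sec:reduction}

We will replace the functions $g_\a$ in \eqref{eq:invariance} by functions that are constant on the cylinders of $\cW_r$. A \textit{system of weights} of length $L$ is a family $w = (w_\a)_{\a \in \cA^L}$ of measurable functions $w_\a \geq 0$ on $\cA^\N$ with $\sum_\a w_\a \leq 1$. Put
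$$S_w(\xi,\omega) = \sum_{\a \in \cA^L} w_\a(\omega) \, e(\xi f_\a(\pi\omega)).$$
For $\b \in \cW_r$ with $p_\b > 0$, let $\P_\b$ and $\E_\b$ denote probability and expectation conditioned on $[\b]$. Define $x_\b = f_\b(0)$ and $Y_\b = (\pi - x_\b)/r$, so that $|Y_\b| \leq 1$ on $[\b]$.

\begin{lemma}\label{lma:reduction}
Let $R \geq 2$, $\xi \geq R^3$ and $r = R/\xi$. Let $w$ be a $\cG_r$-measurable system of weights of any length $L$, and let $w_\a(\b)$ be the value of $w_\a$ on $[\b]$. Then
$$\int |S_w(\xi,\omega)|^2 \, d\P \leq \sum_{\b \in \cW_r} p_\b \sum_{\a,\c \in \cA^L} w_\a(\b) w_\c(\b) \, \Big| \E_\b \, e\big( R (f_\a'(x_\b) - f_\c'(x_\b)) Y_\b \big) \Big| + O(R^{-1}),$$
where the implied constant depends only on $B$ and $D$.
\end{lemma}

\begin{proof}
On $[\b]$, Taylor's formula and \eqref{eq:distortion} give
$$\xi f_\a(\pi\omega) = \xi f_\a(x_\b) + R f_\a'(x_\b) Y_\b + O(\xi r^2),$$
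and $\xi r^2 = R^2/\xi \leq R^{-1}$. Insert this into $S_w$, expand the square and integrate over each cylinder $[\b]$.
\end{proof}

\section{Flattening estimates}\label{sec:flat}

We next show that the transforms in Lemma \ref{lma:reduction} are small at most frequencies. Statements of this kind are due to Kaufman \cite{Kaufman2} and Tsujii \cite{Tsujii} for self-similar measures, and to Rossi and Shmerkin \cite{RS} and Khalil \cite{Khalil} in greater generality. Khalil also allows exceptional scales. We give a direct proof of the version we need. The idea that a sum of many independent copies is smooth at every branching scale is taken from Hochman \cite{Hochman}.

\begin{lemma}[Flattening]\label{lma:flat}
Let $0 < \eta < 1/10$ and $0 < v \leq 1$. There are $\rho \in (0,1/2)$ and $\theta, C > 0$ with the following property. Let $R \geq 2$ and $m = \lceil \log R / \log(1/\rho) \rceil$. Let $Y$ be a random variable with $|Y| \leq 1$. Let $\cF_0 \subset \dots \subset \cF_m$ be $\sigma$-algebras generated by countable partitions, such that on each atom of $\cF_j$ the values of $Y$ lie in an interval of length $\rho^j$, and $\cF_0$ is trivial. Call an index $0 \leq j < m$ \emph{bad} if $\Var(Y \mid \cF_j) < v\rho^{2j}$, and let $G$ be the event that at most $\eta m$ indices are bad. Then
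$$\big\{ t \in [-R,R] : |\E(\one_G \, e(tY))| > R^{-\theta} \big\}$$
can be covered by $CR^{6\eta}$ intervals of length $1$.
\end{lemma}

\begin{proof}
Put $C_\eta = (2e^{1/(2\eta^2)})^\eta$. Choose $\rho \in (0,1/2)$ so small that $\rho^2 \leq v/2$ and $\max\{C_\eta, 5/\sqrt{v}\} \leq \rho^{-\eta}$. Then fix an integer $q \geq \rho^{-4}$. Take $2q$ independent copies $Y_1,\dots,Y_{2q}$ of $Y$ together with their filtrations, and let $\cH_j$ be the product of the copies of $\cF_j$. Define
$$Z = \sum_{i = 1}^q (Y_i - Y_{q+i}), \qquad U_j = \frac{\E(Z \mid \cH_j)}{\sqrt{2q} \, \rho^j}, \qquad \Delta_j = \rho U_{j+1} - U_j.$$
Call $j$ \textit{active} if it is bad for at most $q$ of the copies. This event is $\cH_j$-measurable.

\textbf{Step 1.} Conditionally on $\cH_j$ we have $\Delta_j = (2q)^{-1/2} \sum_{i=1}^{2q} X_i$, where the $X_i$ are independent, have mean zero and satisfy $|X_i| \leq 1$. By Hoeffding's lemma, $\E(e^{s|\Delta_j|} \mid \cH_j) \leq 2e^{s^2/2}$ for $s > 0$.

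If $j$ is not bad for the $i$th copy, then $X_i$ has conditional variance at least $v - \rho^2 \geq v/2$. Since $\cos y \leq 1 - y^2/3$ for $|y| \leq 2$, symmetrisation shows that its conditional characteristic function is at most $e^{-vs^2/6}$ in modulus for $|s| \leq 1$. Thus for active $j$,
$$|\E(e^{is\Delta_j} \mid \cH_j)| \leq e^{-vs^2/12}, \quad |s| \leq \sqrt{2q}.$$
Let $W_j = \exp(-|U_j + \Delta_j|/(2\rho))$. Using the identity
\begin{equation}\label{eq:cauchy}
e^{-|y|} = \frac{1}{\pi} \int_\R \frac{e^{isy}}{1+s^2} \, ds
\end{equation}
and splitting the integral at $|s| = 2\rho\sqrt{2q}$, we obtain for active $j$ that
$$\E(W_j \mid \cH_j) \leq \frac{4\rho}{\sqrt{v}} + \frac{1}{\rho\sqrt{2q}} \leq \frac{5\rho}{\sqrt{v}} \leq \rho^{1-\eta}.$$

\textbf{Step 2.} As $\rho < 1/2$, we have
$$|U_{j+1}| = \frac{|U_j + \Delta_j|}{\rho} \geq |U_j| - |\Delta_j| + \frac{|U_j + \Delta_j|}{2\rho}.$$
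Since $W_j \leq 1$, H\"older's inequality with exponents $1/\eta$ and $1/(1-\eta)$ gives
$$\E(e^{-|U_{j+1}|} \mid \cH_j) \leq e^{-|U_j|} \, C_\eta \, \E(W_j \mid \cH_j)^{1-\eta}.$$
The factor multiplying $e^{-|U_j|}$ is always at most $\rho^{-\eta}$, and it is at most $\rho^{-\eta}\rho^{1-2\eta}$ when $j$ is active. Let $A_j$ be the number of active indices less than $j$. It follows that $e^{-|U_j|} \rho^{\eta j} \rho^{-(1-2\eta)A_j}$ is a supermartingale, with initial value $1$.

Let $G^*$ be the event that $G$ occurs for all $2q$ copies. On $G^*$ there are at most $2q\eta m$ pairs consisting of a copy and an index that is bad for it. Hence $A_m \geq (1-2\eta)m$ on $G^*$, and
$$\E(\one_{G^*} e^{-|U_m|}) \leq \rho^{-\eta m} \rho^{(1-2\eta)^2 m} \leq \rho^{(1-5\eta)m}.$$

\textbf{Step 3.} Put $s_0 = \sqrt{2q} \, \rho^m \asymp R^{-1}$ and $\Phi(t) = \E(\one_G e^{itY})$. We have $|Z - \E(Z \mid \cH_m)| \leq 2q\rho^m$, so $|Z|/s_0 \geq |U_m| - \sqrt{2q}$. Also $\E(\one_{G^*} e^{itZ}) = |\Phi(t)|^{2q}$. By \eqref{eq:cauchy} and Step 2,
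$$\frac{s_0}{\pi} \int_\R \frac{|\Phi(t)|^{2q}}{1 + s_0^2t^2} \, dt = \E(\one_{G^*} e^{-|Z|/s_0}) \lesssim R^{-1+5\eta}.$$
Therefore $\int_{|t| \leq 7R} |\Phi(t)|^{2q} \, dt \lesssim R^{5\eta}$. Put $\theta = \eta/(2q+1)$. The function $\Phi$ is $1$-Lipschitz. So if $|t| \leq R$ and $|\Phi(2\pi t)| > R^{-\theta}$, then $|\Phi| \geq R^{-\theta}/2$ on the interval of length $R^{-\theta}$ centred at $2\pi t$. A $1$-separated set of such $t$ therefore has $O(R^{5\eta + (2q+1)\theta}) = O(R^{6\eta})$ elements. Taking a maximal such set proves the lemma.
\end{proof}

Let $\cE(R,\eta)$ be the finite family of all unions of at most $R^\eta$ intervals $[i/R,(i+1)/R)$, $i \in \Z$, that meet $[-D,D]$. The concentration of the derivatives with respect to a system of weights $w$ of length $L$ is measured by
$$Q_w(R,\eta) = \int \max_{E \in \cE(R,\eta)} \sum_{\a \in \cA^L} w_\a(\omega) \, \one_E(f_\a'(\pi\omega)) \, d\P(\omega).$$
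Note that the set $E$ is allowed to depend on $\omega$.

\begin{prop}\label{prop:key}
Let $0 < \eta < 1/10$ and $0 < v \leq 1$. There are $\theta > 0$ and $R_0 \geq 2$ such that for all $R \geq R_0$, all $\xi \geq R^3$ and every $\cG_{R/\xi}$-measurable system of weights $w$,
$$\int |S_w(\xi,\omega)|^2 \, d\P \leq R^{-\theta} + \frac{\beta(v)}{\eta} + Q_w(R,7\eta).$$
\end{prop}

\begin{proof}
Put $r = R/\xi$. For each $\b \in \cW_r$ with $p_\b > 0$, apply Lemma \ref{lma:flat} to $Y_\b$ under $\P_\b$, with the $\sigma$-algebras $\cG_{r\rho^j}$ and with $2DR$ in place of $R$. We obtain an event $G_\b$, an exponent $\theta_0 > 0$ independent of $\b$, and a union $Z_\b$ of $O(R^{6\eta})$ unit intervals such that
$$|\E_\b \, e(tY_\b)| \leq R^{-\theta_0} + (1 - \P_\b(G_\b)) + \one_{Z_\b}(t), \quad |t| \leq 2DR.$$
The index $j$ is bad exactly when $\Var(\pi \mid \cG_{r\rho^j}) < v(r\rho^j)^2$. So Markov's inequality gives $\sum_\b p_\b (1 - \P_\b(G_\b)) \leq \beta(v)/\eta$.

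Now fix $\b$ and $\c$, and suppose that $R(f_\a'(x_\b) - f_\c'(x_\b)) \in Z_\b$. For $\omega \in [\b]$ and large $R$ we have $|f_\a'(\pi\omega) - f_\a'(x_\b)| \leq BDr \leq R^{-1}$. Hence $f_\a'(\pi\omega)$ belongs to
$$[-D,D] \cap \big( f_\c'(x_\b) + R^{-1}(Z_\b + [-1,1]) \big).$$
For large $R$ this set lies in a member of $\cE(R,7\eta)$ that does not depend on $\a$. Sum over $\a$, then over $\c$ and $\b$. The terms $\one_{Z_\b}$ contribute at most $Q_w(R,7\eta)$ to the bound in Lemma \ref{lma:reduction}. The proposition follows with any $\theta < \min\{\theta_0,1\}$.
\end{proof}

\section{Non-linearity and non-concentration}\label{sec:nonconc}

\subsection{Non-linearity along the past}

We first express condition (4) in terms of the function $N(\omega) = N_{\omega^-}(\pi\omega)$. The last part of the proof adapts the classical maximal atom argument for stationary measures.

\begin{lemma}\label{lma:N}
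Every measurable solution of \eqref{eq:cohom} is equal to $N$ almost everywhere. Condition \emph{(4)} holds if and only if $N \neq 0$ almost everywhere, and it is implied by \eqref{eq:second}.
\end{lemma}

\begin{proof}
Writing $\c = \omega_1 \dots \omega_n$, we have by \eqref{eq:chain} that
\begin{equation}\label{eq:cocycle}
N(\sigma^n\omega) = N_\c(\pi\sigma^n\omega) + f_\c'(\pi\sigma^n\omega) N(\omega).
\end{equation}
A solution $u$ of \eqref{eq:cohom} satisfies the same identity. So $|N - u| \circ \sigma^n \leq D\gamma^{-n}|N - u|$ for all $n$, and invariance of $\P$ forces $u = N$. In particular, (4) holds if $N \neq 0$ almost everywhere. If $\P(N = 0) > 0$, then by Poincar\'e recurrence there is $n \geq 1$ with $\P(N = N \circ \sigma^n = 0) > 0$. Then \eqref{eq:cocycle} shows that \eqref{eq:second} fails.

It remains to show that (4) fails if $\P(N = 0) > 0$. For $y \in \cA^\N$ let $\nu_y$ be the conditional law of $N$ given $\omega^+ = y$, and let $M(y)$ be the largest mass of an atom of $\nu_y$. For a word $\c$ define the injective affine map $A_{\c,y}(t) = N_\c(\pi y) + f_\c'(\pi y) t$. By \eqref{eq:cocycle},
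\begin{equation}\label{eq:stationary}
\nu_y = \sum_{a \in \cA} g_a(y) \, A_{a,y} \nu_{ay}.
\end{equation}
Thus $M(y) \leq \sum_a g_a(y) M(ay)$. Both sides have the same integral, so they agree almost everywhere. This says that $M = \E(M \circ \sigma^{-1} \mid \omega^+)$ on $\cA^\Z$. Comparing $L^2$ norms gives $M = M \circ \sigma^{-1}$, so $M$ is constant by ergodicity. The constant is positive because $\P(N = 0) > 0$.

Let $Z(y) \subset [-B,B]$ be the non-empty set of atoms of $\nu_y$ of mass $M$. By \eqref{eq:stationary}, for almost every $y$ we have $Z(y) \subset A_{a,y} Z(ay)$ whenever $g_a(y) > 0$. Iterating, for almost every $\omega$ and $\c = \omega_{-n+1} \dots \omega_0$, every point of $Z(\omega^+)$ lies within $BD\gamma^{-n}$ of $N_\c(\pi\omega)$. Letting $n \to \infty$ gives $Z(\omega^+) = \{N(\omega)\}$. So $N$ is almost surely a function of $\omega^+$. By \eqref{eq:cocycle} this function solves \eqref{eq:cohom}, and it vanishes on a set of positive measure.
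\end{proof}

\subsection{Non-concentration for ergodic measures}

Write $Q_L$ for $Q_w$ with the weights $w = (g_\a)_{\a \in \cA^L}$.

\begin{prop}\label{prop:nonconc}
Under the assumptions of Theorem \ref{thm:main}, for every $k \in \N$ there is $\eta > 0$ such that
$$\limsup_{R \to \infty} \, \inf_{L \in \N} Q_L(R,\eta) \leq \frac{1}{k}.$$
\end{prop}

\begin{proof}
Define
$$\kappa = \frac{\log \gamma}{5k\lambda} \leq \frac15, \qquad \eta = \frac{\kappa\delta}{7}, \qquad \ell = \Big\lfloor \frac{\log R}{4k\lambda} \Big\rfloor, \qquad s = R^{-\kappa}.$$
For large $R$ we have $D\gamma^{-\ell} \leq s$. For $1 \leq j \leq k$ choose measurably a set $E_j(\omega^+) \in \cE(R,\eta)$ attaining the maximum in the definition of $Q_{j\ell}(R,\eta)$. Put
$$A_j = \{\omega \in \cA^\Z : f_{\omega_{-j\ell+1} \dots \omega_0}'(\pi\omega) \in E_j(\omega^+)\},$$
so that $\P(A_j) = Q_{j\ell}(R,\eta)$. Since $\sum_j \P(A_j) \leq 1 + \sum_{i < j} \P(A_i \cap A_j)$, it is enough to prove that $\P(A_i \cap A_j) \to 0$ as $R \to \infty$ for fixed $i < j$.

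\textbf{Step 1.} Write
$$\a = \omega_{-j\ell+1} \dots \omega_{-i\ell}, \qquad \c = \omega_{-i\ell+1} \dots \omega_0, \qquad x = \pi\omega, \qquad y = f_\c(x) = \pi\sigma^{-i\ell}\omega.$$
Both words have length between $\ell$ and $k\ell$. Fix $\eps > 0$, and call $\omega$ \textit{regular} if
\begin{itemize}
\item[(i)] $|f_{\a\c}'(x)| \geq R^{-1/2}$ and $|f_\c'(x)| \geq R^{-1/2}$;
\item[(ii)] $g_{\a\c}(\omega^+) \leq R^\eta p_\a p_\c$;
\item[(iii)] $\mu(B(y,2s)) \leq s^{\delta/2}$;
\item[(iv)] $|N_\a| \geq \eps$ on $B(y,\eps) \cap [0,1]$.
\end{itemize}
By Lemma \ref{lma:regular} and invariance, (i)--(iii) hold with probability tending to $1$. For (i) we use that $e^{-2\lambda k\ell} \geq R^{-1/2}$. Next, $N_\a$ is within $BD\gamma^{-\ell}$ of $N_\zeta$, where $\zeta$ is the past of $\sigma^{-i\ell}\omega$. So for large $R$, condition (iv) fails with probability at most
$$\chi(\eps) = \P\big( |N_{\omega^-}| < 2\eps \text{ at some point of } B(\pi\omega,\eps) \cap [0,1] \big).$$
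Each $N_{\omega^-}$ is continuous, and $N \neq 0$ almost surely by Lemma \ref{lma:N}. Hence $\chi(\eps) \to 0$ as $\eps \to 0$.

\textbf{Step 2.} Let $\omega \in A_i \cap A_j$ be regular. By the chain rule,
$$\log |f_\a'(y)| = \log |f_{\a\c}'(x)| - \log |f_\c'(x)|.$$
By (i), each term on the right lies in one of at most $R^\eta$ intervals of length $2R^{-1/2}$, and these intervals depend only on $\omega^+$. So $\log |f_\a'(y)|$ lies in a union $E^*(\omega^+)$ of at most $R^{2\eta}$ intervals of length $4R^{-1/2}$.

Fix $\omega^+$ and $\a$, and cut $[0,1]$ into $\lceil 1/\eps \rceil$ intervals of length at most $\eps$. If one of them contains a point $y$ satisfying (iv), then $\log |f_\a'|$ is monotone on it, with derivative at least $\eps$ in modulus. Hence the points $y$ that satisfy (iv) and $\log |f_\a'(y)| \in E^*(\omega^+)$ are covered by $\lceil 1/\eps \rceil R^{2\eta}$ intervals of length $4R^{-1/2}/\eps$. This length is at most $s$ for large $R$.

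\textbf{Step 3.} Let $J$ be one of these intervals. Consider the words $\c \in \cA^{i\ell}$ such that $f_\c(x)$ lies in $J$ and satisfies (iii). If there is such a word, call its point $y_0$. Since $|I_\c| \leq s$, all the intervals $I_\c$ in question lie in $B(y_0,2s)$. So the sum of their masses $p_\c$ is at most $\mu(B(y_0,2s)) \leq s^{\delta/2}$.

Given $\omega^+$, the word $\a\c$ has conditional probability $g_{\a\c}(\omega^+)$. Therefore (ii) gives
$$\P(\omega \in A_i \cap A_j, \ \omega \text{ regular}) \leq R^\eta \sum_\a p_\a \, \lceil 1/\eps \rceil R^{2\eta} s^{\delta/2} = \lceil 1/\eps \rceil R^{3\eta - \kappa\delta/2}.$$
This tends to $0$ by the choice of $\eta$. Thus $\limsup_{R \to \infty} \P(A_i \cap A_j) \leq \chi(\eps)$, and we let $\eps \to 0$.
\end{proof}

\subsection{Non-concentration for equilibrium states}

Theorem \ref{thm:rate} requires a power saving. Here we use a tree argument and the Cauchy--Schwarz inequality, following Leclerc \cite{Leclerc} and \cite{LPS}; see also \cite{BD}. Throughout this subsection we assume the hypotheses of Theorem \ref{thm:rate}. We say that \textit{uniform non-integrability} (UNI) holds if $N_\zeta(x_0) \neq N_{\zeta'}(x_0)$ for some $x_0 \in K$ and some pasts $\zeta,\zeta'$. For $y \neq y'$ in $[0,1]$ let
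$$\overline{N}_\a(y,y') = \frac{\log |f_\a'(y)| - \log |f_\a'(y')|}{y - y'},$$
which is the mean value of $N_\a$ between $y$ and $y'$.

\begin{lemma}\label{lma:tree}
For every $t > 0$ there is $\kappa > 0$ such that the following hold for all $\ell \in \N$ and all intervals $J$ with $|J| \leq e^{-t\ell}$.
\begin{itemize}
\item[(1)] $\sum_{\a \in \cA^\ell : \, I_\a \cap J \neq \emptyset} p_\a \lesssim e^{-\kappa\ell}$.
\item[(2)] Under \emph{UNI}, $\sum_{\a \in \cA^\ell} p_\a \one_J(\overline{N}_\a(y,y')) \lesssim e^{-\kappa\ell}$ uniformly in $y \neq y'$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) As $K$ has two points, there are words $\u,\v$ of the same length $m$ such that $I_\u$ and $I_\v$ are at distance $c_1 > 0$. If $c_1 \gamma_0^{|\b|} > |J|$, then $J$ misses $I_{\b\u}$ or $I_{\b\v}$. By \eqref{eq:gibbs}, both $p_{\b\u}/p_\b$ and $p_{\b\v}/p_\b$ are at least some constant $c_2 > 0$. Read $\a$ from the left in blocks of length $m$. Each of the first $c_3\ell - O(1)$ blocks rules out the event $I_\a \cap J \neq \emptyset$ with conditional probability at least $c_2$, where $c_3 = c_3(t) > 0$. This gives (1).

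(2) Let $\u',\v'$ be long suffixes of $\zeta,\zeta'$ of equal length. There are $c > 0$ and a neighbourhood $U$ of $x_0$ on which $|N_{\w\u'} - N_{\w'\v'}| \geq c$ for all words $\w,\w'$. Choose a word $\d$ with $I_\d \subset U$, and put $\u = \u'\d$ and $\v = \v'\d$. By \eqref{eq:chain}, for every word $\b$,
$$N_{\w\u\b} - N_{\w'\v\b} = f_{\d\b}' \cdot (N_{\w\u'} - N_{\w'\v'}) \circ f_{\d\b}.$$
This continuous function has modulus at least $c_1\gamma_0^{|\b|}$ on $[0,1]$, where $c_1 = c\gamma_0^{|\d|}$. So it has constant sign, and its mean values satisfy the same lower bound. Suppose that $c_1\gamma_0^{|\b|} > |J|$. Then $\overline{N}_\a(y,y') \notin J$ either for all $\a$ ending in $\u\b$, or for all $\a$ ending in $\v\b$. Now argue as in (1), reading $\a$ from the right.
\end{proof}

\begin{prop}\label{prop:gibbsnonconc}
There is $\kappa > 0$ such that for all $k \in \N$, all $x \in [0,1]$ and all intervals $J$ of length $e^{-k}$,
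$$\sum_{\a \in \cA^k} p_\a \one_J(\log |f_\a'(x)|) \lesssim e^{-\kappa k}.$$
\end{prop}

\begin{proof}
We may assume that $k$ is large. Suppose first that UNI holds. Split $\a = \b\c$ with $|\b| = \lfloor k/2 \rfloor$. By \eqref{eq:gibbs}, it is enough to bound the probability $q$ that
\begin{equation}\label{eq:inJ}
\log |f_\b'(f_\c(x))| + \log |f_\c'(x)| \in J,
\end{equation}
when $\b$ and $\c$ are independent with laws $(p_\b)$ and $(p_\c)$. Take independent copies $\b_1,\b_2,\c_1,\c_2$ and put $y_j = f_{\c_j}(x)$. By two applications of the Cauchy--Schwarz inequality, \eqref{eq:inJ} holds for all four pairs $(\b_i,\c_j)$ with probability at least $q^4$. On this event, taking the alternating sum shows that $y_1 = y_2$ or
$$|y_1 - y_2| \cdot |\overline{N}_{\b_1}(y_1,y_2) - \overline{N}_{\b_2}(y_1,y_2)| \leq 2e^{-k}.$$
So either $|y_1 - y_2| \leq e^{-k/2}$, or the second factor is at most $2e^{-k/2}$. Both events have exponentially small probability by Lemma \ref{lma:tree}. For the first we condition on $\c_2$, and for the second on $\b_2,\c_1,\c_2$.

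Suppose now that UNI fails, so that $u = N_\zeta|_K$ does not depend on $\zeta$. By \eqref{eq:chain}, $u \circ \pi$ solves \eqref{eq:cohom}. Hence we are in case (2) of Theorem \ref{thm:rate}. The maps $f_\a$ then extend holomorphically to a fixed complex neighbourhood of $[0,1]$, on which uniform contraction and bounded distortions persist with other constants. So every $N_\zeta$ is analytic. By Lemma \ref{lma:tree}(1) the set $K$ is infinite, and thus all the $N_\zeta$ are equal to one analytic function $u$ on $[0,1]$. We have $N_a = u - f_a' \cdot (u \circ f_a)$, and $u \not\equiv 0$ since some $f_a$ is not affine. If $H$ is a primitive of $u$, then there are constants $c_a$ such that
$$\log |f_\a'(x)| = c_{a_1} + \dots + c_{a_k} + H(x) - H(f_\a(x)), \quad \a \in \cA^k.$$
The sum of the constants takes at most $(k+1)^{\sharp\cA}$ values. As $H$ is analytic and not constant, there is $d \in \N$ such that the preimage under $H$ of any interval of length $e^{-k}$ is covered by $O(1)$ intervals of length $e^{-k/d}$. So $\log |f_\a'(x)| \in J$ forces $I_\a$ to meet one of $O((k+1)^{\sharp\cA})$ intervals of length $e^{-k/d}$. Lemma \ref{lma:tree}(1) completes the proof.
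\end{proof}

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:maps} and \ref{thm:rate}}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\eps > 0$. We choose the parameters in the following order.
\begin{itemize}
\item[(1)] By Proposition \ref{prop:nonconc}, choose $\eta \in (0,1/10)$ such that for every large $R$ there is $L$ with $Q_L(R,7\eta) < \eps$.
\item[(2)] By Lemma \ref{lma:branching}, choose $v \in (0,1]$ with $\beta(v) < \eps\eta$.
\item[(3)] With $\theta$ and $R_0$ from Proposition \ref{prop:key}, fix $R \geq R_0$ and $L$ such that $R^{-\theta} < \eps$ and $Q_L(R,7\eta) < \eps$.
\end{itemize}
For $\xi \geq R^3$ and $\a \in \cA^L$ put $w_\a = \E(g_\a \mid \cG_{R/\xi})$, and let $\Delta(\xi) = \sum_\a \|w_\a - g_\a\|_{L^1(\P)}$. Each term of this sum tends to $0$ as $\xi \to \infty$ by the martingale convergence theorem, and is at most $2p_\a$. Hence $\Delta(\xi) \to 0$. Moreover $Q_w(R,7\eta) \leq Q_L(R,7\eta) + \Delta(\xi)$. By \eqref{eq:invariance} and Proposition \ref{prop:key},
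$$|\widehat\mu(\xi)| \leq \Delta(\xi) + \Big( \int |S_w(\xi,\omega)|^2 \, d\P \Big)^{1/2} \leq \Delta(\xi) + \big(3\eps + \Delta(\xi)\big)^{1/2}.$$
Thus $\limsup_{\xi \to \infty} |\widehat\mu(\xi)| \leq \sqrt{3\eps}$, and $\eps$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:maps}]
We begin with case (1). In the interval case, extend $T$ to a $C^2$ map of $\R$ with bounded first and second derivatives. Let $\Lambda > 1$ be a bound for $|T'|$, and let $h > 0$ be the entropy of $\mu$. Ruelle's inequality $h \leq \max\{0,\int \log |T'| \, d\mu\}$ \cite{Ruelle} shows that $\log |T'|$ is integrable, with integral $\lambda > 0$. By the Brin--Katok theorem \cite{BK}, for almost every $x$ and all small $\eps$, the Bowen ball of order $n$ and radius $\eps$ about $x$ has measure at most $e^{-nh/2}$ for large $n$. It contains $B(x,\eps\Lambda^{-n}/2)$, so $\Hd \mu > 0$. In particular $\mu$ is non-atomic.

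\textbf{Step 1.} We recall the construction of inverse branches along typical backward orbits, see Ledrappier \cite{Ledrappier}. Let $\widetilde\mu$ be the natural extension of $\mu$ to the space of orbits $\widetilde{x} = (x_i)_{i \in \Z}$. By Birkhoff's theorem, for almost every $\widetilde{x}$ there is $M \in \N$ such that
\begin{equation}\label{eq:pesin}
|(T^n)'(x_{-n})| \geq M^{-1} e^{0.9\lambda n} \quad \text{and} \quad |T'(x_{-n})| \geq M^{-1} e^{-0.1\lambda n}, \quad n \geq 0.
\end{equation}
As $T''$ is bounded, there is $c > 0$ with the following property. If $T'(z) \neq 0$, then $T$ has an inverse branch on $B(Tz,c|T'(z)|^2)$ that sends $Tz$ to $z$ and has derivative at most $e^{0.1\lambda}/|T'(z)|$ in modulus. Choose $r_0 = r_0(M) \in (0,1/2)$ such that $r_0 M e^{-0.8\lambda n} \leq cM^{-2} e^{-0.2\lambda(n+1)}$ for all $n \geq 0$. By induction, the branch $\psi_n$ of $T^{-n}$ with $\psi_n(x_0) = x_{-n}$ is defined on $B(x_0,r_0)$ and satisfies
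$$|\psi_n'| \leq \frac{e^{0.1\lambda n}}{|(T^n)'(x_{-n})|} \leq Me^{-0.8\lambda n}.$$
The $k$th of the single branches composing $\psi_n$ has $|\psi''/\psi'| \lesssim |T'(x_{-k})|^{-2} \leq M^2e^{0.2\lambda k}$. So the chain rule \eqref{eq:chain} gives $|\psi_n''/\psi_n'| \lesssim M^3$, uniformly in $n$.

\textbf{Step 2.} Choose $n_0 = n_0(M)$ with $Me^{-0.8\lambda n_0} \leq 1/4$. Periodic points have measure zero. Hence, up to a null set, the space of orbits is a countable disjoint union of sets $G$ of positive measure of the following kind. On $G$, the bounds \eqref{eq:pesin} hold with a fixed $M$, and $x_0$ lies in a fixed interval $J_0$ of length at most $r_0/4$ such that $T^nJ_0 \cap J_0 = \emptyset$ for $0 < n < n_0$. Let $\mu_G$ be the law of $x_0$ under $\widetilde\mu$ conditioned on $G$. Then $\mu = \sum_G \widetilde\mu(G) \mu_G$, and it is enough to prove that each $\mu_G$ is Rajchman.

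Let $J$ be the closed interval of length $r_0$ concentric with $J_0$, which we identify affinely with $[0,1]$. If $\widetilde{x} \in G$ first returns to $G$ at time $n$, then $n \geq n_0$. By Step 1, applied to the returning orbit, the branch of $T^{-n}$ sending $x_n$ to $x_0$ is defined on $J$. It has derivative at most $1/4$ and bounded distortion, and so it maps $J$ into $J$. Let $f_a$, $a \in \cA$, be the branches that arise, labelled together with their return times $n(a)$. Conditions (1) and (2) hold. The branches at successive returns form a stationary ergodic sequence. Its law $\P$ satisfies $\pi\P = \mu_G$, and $\Hd \mu_G \geq \Hd \mu > 0$.

Distinct branches with the same return time $n$ have disjoint images, since two branches of $T^{-n}$ on $J$ that agree at a point agree everywhere. These images have length at least $\Lambda^{-n}|J|$, so there are at most $\Lambda^n$ of them. Thus $\sum_a (e\Lambda)^{-n(a)} \leq 1$, and by Jensen's inequality both sums in (3) are $O(\sum_a p_a n(a))$. This is finite by Kac's formula. Finally, each composition of the $f_a$ is a local inverse of an iterate of $T$, so our hypothesis gives \eqref{eq:second}. Theorem \ref{thm:main} now proves case (1).

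\textbf{Step 3.} In case (2), the function $(T^n)''$ has finitely many zeros unless $T^n$ is affine. By case (1) it suffices to exclude the latter. An affine self-map of an interval has zero entropy. On the circle, let $dx + P(x)$ be a lift of $T$, with $P$ periodic, and suppose that its $n$th iterate is $d^nx + c$. Positive entropy forces $|d| \geq 2$. The two maps commute, so $P(d^nx + c) - d^nP(x)$ is constant. Comparing oscillations shows that $P$ is constant, which is excluded.

In case (3), the maps $f_a(x) = 1/(x+a)$, $a \in \N$, satisfy (1) and (2). Since $\sum_a |I_a| = 1$, a finite Lyapunov exponent implies (3), and then $\Hd \mu = h/\lambda > 0$. Every composition has the form $(p + p'x)/(q + q'x)$ with $q' \geq 1$ and determinant $\pm 1$. Its second derivative never vanishes, so \eqref{eq:second} holds and Theorem \ref{thm:main} applies.

For the last statement, use the maps $z \mapsto F((F^{-1}(z) + a)/d)$, $0 \leq a < d$. They satisfy (1)--(3), and $\Hd F\mu > 0$. Differentiating shows that $u = -(F''/(F')^2) \circ F^{-1} \circ \pi$ solves \eqref{eq:cohom}. By Lemma \ref{lma:N} we have $N = u \neq 0$ almost everywhere, so (4) holds.
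\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rate}]
Put $R_k = (e/\gamma_0)^k$ and $n = \lfloor c \log \xi \rfloor$, where $c = 1/(3\log(e/\gamma_0))$. Then $R_k^3 \leq \xi$ for $k \leq n$. Fix $\omega^* \in \cA^\N$ and define $\phi_n(\omega) = \phi(\omega_1 \dots \omega_n \omega^*)$. This potential is normalised, and $|\phi - \phi_n| \leq \var_n(\phi)$. Write $e_\xi(\omega) = e(\xi\pi\omega)$. We claim that there is $\alpha' > 0$, independent of $\xi$, such that
\begin{equation}\label{eq:iterates}
\|\cL_{\phi_n}^k e_\xi\|_{L^2(\P)} \lesssim e^{-\alpha' k}, \quad 0 \leq k \leq n.
\end{equation}

Indeed, $\cL_{\phi_n}^k e_\xi = S_w(\xi,\cdot)$ for the weights $w_\a(\omega) = e^{S_k\phi_n(\a\omega)}$, $\a \in \cA^k$. They depend only on the first $n$ symbols of $\omega$. Since $R_k/\xi \leq R_n^{-2} < \gamma_0^n$, every word in $\cW_{R_k/\xi}$ is longer than $n$. So the weights are $\cG_{R_k/\xi}$-measurable. Also $k \var_n(\phi) \leq \sum_j \var_j(\phi)$, so $w_\a \lesssim p_\a$ by \eqref{eq:gibbs}. As $|f_\a'| \geq \gamma_0^k$, confining $f_\a'(x)$ to an interval of length $1/R_k$ confines $\log |f_\a'(x)|$ to an interval of length $e^{-k}$. Proposition \ref{prop:gibbsnonconc} therefore gives
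$$Q_w(R_k,7\eta) \lesssim R_k^{7\eta} e^{-\kappa k} \leq e^{-\kappa k/2}$$
for a small fixed $\eta > 0$. By Lemma \ref{lma:branching} we can fix $v$ with $\beta(v) = 0$. Now \eqref{eq:iterates} follows from Proposition \ref{prop:key} when $R_k \geq R_0$. It is trivial for the boundedly many remaining $k$.

Since $\cL_\phi^*\P = \P$, every bounded measurable $F$ satisfies
$$\Big| \int F \, d\P - \int \cL_{\phi_n} F \, d\P \Big| = \Big| \int (1 - e^{\phi_n - \phi}) F \, d\P \Big| \lesssim \var_n(\phi) \|F\|_{L^1(\P)}.$$
Apply this to $F = \cL_{\phi_n}^k e_\xi$ for $0 \leq k < n$ and sum. By \eqref{eq:iterates} we obtain
$$|\widehat\mu(\xi)| \lesssim e^{-\alpha' n} + \var_n(\phi) \sum_{k < n} e^{-\alpha' k} \lesssim \xi^{-c\alpha'} + \var_n(\phi). \qedhere$$
\end{proof}

\section{Proof of Theorem \ref{thm:sharp}}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(1)]
Consider the compact space of invariant measures on $\{1,2\}^\N$, projected by the branches $1/(x+1)$ and $1/(x+2)$. For each $j$, the measures with $|\widehat\mu(\xi)| > 1/2$ for some $\xi > j$ form an open set. By Dirichlet's theorem on simultaneous approximation, this set contains every measure supported on a periodic orbit. Such measures are dense, and the non-atomic ergodic measures are residual \cite{Sigmund}. Baire's theorem gives the first example.

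For the second, let the partial quotients be independent and equal to $q_j$ with probability $1/(j(j+1))$, $j \geq 1$. This measure has finite positive entropy. We choose the increasing integers $q_j$ inductively. Let $\xi_j \geq j$ be a common multiple of the denominators of all continued fractions with at most $j^2$ partial quotients taken from $\{q_1,\dots,q_{j-1}\}$, and take $q_{j+1} > \max\{q_j, j\xi_j\}$. A partial quotient is at least $q_j$ with probability $1/j$. So with probability tending to $1$, the first such partial quotient occurs among the first $j^2$ and is at least $q_{j+1}$. In that case $x$ is within $1/q_{j+1}$ of a point of $\xi_j^{-1}\Z$. Hence $\widehat\mu(\xi_j) \to 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(2)]
Choose integers $n_1 < n_2 < \dots$ such that $2^{n/2}v_n$ increases for $n \geq n_1$, and such that $\eps_j = v_{n_j}$ satisfies $\eps_1 \leq 1/8$ and $\eps_{j+1} \leq \eps_j/2$. Put $\xi_j = 2^{n_j}$, and define a normalised potential by
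$$e^{\phi(0\omega)} = 1 - e^{\phi(1\omega)} = \frac12 + \sum_{j \geq 1} \eps_j \cos(2\pi \xi_j \cdot \pi\omega) \in \Big[\frac14,\frac34\Big].$$
Both maps have derivative at most $1/2$, so
$$\var_n(\phi) \lesssim \sum_j \eps_j \min\{1,2^{n_j - n}\} \leq \sum_{n_j \geq n} \eps_j + v_n \sum_{n_j < n} 2^{(n_j - n)/2} \lesssim v_n.$$
Let $\P$ be an extreme point of the set of equilibrium states, which is ergodic. Its entropy is at least $\log(4/3)$, and $I_0$ and $I_1$ are disjoint, so $\Hd \mu > 0$. We have $f_0', f_1' > 0$, $N_0 = 0$ and $N_1 > 0$. By \eqref{eq:chain}, $N(\omega) > 0$ unless $\omega^-$ consists of zeros, which has probability zero. Thus the assumptions of Theorem \ref{thm:main} hold.

Let $\chi$ be a smooth compactly supported function equal to $1$ on $I_0$ and to $0$ on $I_1$. Since $\cL_\phi^*\P = \P$ and $f_0(x) = x/3$,
$$\widehat{\chi\mu}(3\xi_j) = \int e^{\phi(0\omega)} e(\xi_j \pi\omega) \, d\P = \frac12 \widehat\mu(\xi_j) + \sum_{i \geq 1} \frac{\eps_i}{2} \big( \widehat\mu(\xi_j - \xi_i) + \widehat\mu(\xi_j + \xi_i) \big).$$
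Put $M_j = \sup_{|\xi| \geq \xi_j/2} |\widehat\mu(\xi)|$. As $|\xi_j - \xi_i| \geq \xi_j/2$ for $i \neq j$, the right-hand side equals $\eps_j/2 + O(M_j)$. The left-hand side equals $(\widehat\chi * \widehat\mu)(3\xi_j)$, which is $O(M_j + \xi_j^{-2})$. Since $\eps_j \gtrsim \xi_j^{-1/2}$, we conclude that $M_j \gtrsim \eps_j$ for large $j$. Hence there is $\xi \geq 2^{n_j - 1}$ with
$$|\widehat\mu(\xi)| \gtrsim v_{n_j} \geq v_{\lceil \log_2 \xi \rceil + 1},$$
as required.
\end{proof}

\end{document}
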